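# The charged Riemannian Penrose inequality in all dimensions, and the dilaton conjecture of Khuri, Weinstein and Yamada

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp Riemannian Penrose inequality with electric charge, with rigidity, in every dimension $n\ge3$. The horizon may be disconnected, the manifold need not be spin, and charged matter is allowed. The same argument gives sharp Penrose inequalities for Einstein–Maxwell–dilaton theory with arbitrary coupling and for several multi-charge theories. This settles the source-free form of a 2014 conjecture of Khuri, Weinstein and Yamada. The proof attaches long cylinders to the horizon and removes the charge by a conformal change, which reduces the problem to the uncharged inequality.

## 1. Introduction

### Setting

Let $n\ge3$ and $\omega=|S^{n-1}|$. An end is *asymptotically flat* if it has coordinates in which $g-\delta=O_2(|x|^{-\tau})$ for some $\tau>\frac{n-2}2$, and the scalar curvature $R$ is integrable. The ADM mass $m$ is normalized so that the Schwarzschild exterior
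$$g_\mu=N^{-2}dr^2+r^2g_{S^{n-1}},\qquad N=\sqrt{1-2\mu r^{2-n}},\qquad r^{n-2}\ge2\mu, \tag{1.1}$$
has mass $\mu$.

Throughout, $(M^n,g)$ is smooth, connected and complete. It has one end, which is asymptotically flat, and a nonempty compact smooth boundary $\Sigma$.

An *exterior region* is a set $\Omega\subset M$ of finite perimeter with $M\setminus\Omega$ bounded. Its perimeter $|\partial\Omega|$ includes the part of $\partial\Omega$ lying on $\Sigma$. Put $A(M,g)=\inf_\Omega|\partial\Omega|$. We call $\Sigma$ a *horizon* if it is minimal and strictly outer-minimizing, meaning that $\Omega=M$ is the unique minimizer up to null sets. For $n\le7$, an outermost minimal boundary is a horizon. We write
$$\rho=(|\Sigma|/\omega)^{\frac{n-2}{n-1}}.$$

An *electric field* is a smooth vector field $E=O(|x|^{-1-\tau})$ with integrable divergence. Its charge is $Q=\omega^{-1}\lim_{r\to\infty}\int_{S_r}\langle E,\nu\rangle$.

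### Previous results

The charged Penrose conjecture asserts that $\rho\le m+\sqrt{m^2-Q^2}$ when $R\ge(n-1)(n-2)|E|^2$ and $\operatorname{div}E=0$.

* **No charge.** The inequality is due to Huisken–Ilmanen [HI] and Bray [B] for $n=3$, to Bray–Lee [BL] for $n\le7$, and to Bi–Zhu [BZ] for all $n$.
* **Dimension three.** For connected horizons it follows from Jang [J] and [HI]; see [DK]. The general case is due to Khuri–Weinstein–Yamada [KWY1]. Compactly supported charge densities are treated in [KWY2], as corrected by McCormick [Mc1]. These proofs use the monotonicity of the Hawking mass, which is special to $n=3$. The recent results beyond time symmetry [Do, Ng] are also three-dimensional.
* **Higher dimensions.** The conjecture was formulated by de Lima–Girão–Lozório–Silva [LGLS], who proved it for certain Euclidean graphs. It is also known in spherical symmetry [KMM]. To my knowledge the general case was open for every $n\ge4$. The weaker inequality $m\ge|Q|$ of [GHHP] was extended to higher dimensions by Raulot [R1, R2] for spin manifolds. McCormick [Mc2] removed the spin assumption, with a sign condition on the flux through a minimal boundary.
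* **Dilatons.** Khuri–Weinstein–Yamada conjectured a Penrose inequality for $n=3$ and dilaton coupling $1$ [KWY2, Conjecture 1.7], and left other couplings for future work. I know of no proof, even for connected horizons.

### New results

**Theorem A.** *Let $n\ge3$, let $\Sigma$ be a horizon, and let $E$ be an electric field with*
$$R\ge(n-1)(n-2)|E|^2+2(n-1)|\operatorname{div}E|.$$
*Then $m>|Q|$ and*
$$\rho\le m+\sqrt{m^2-Q^2}.$$
*Equality holds if and only if $(M,g,E)$ is the exterior of the canonical slice of a subextremal Reissner–Nordström–Tangherlini black hole.*

When $\rho\ge|Q|$, this says $m\ge\frac12(\rho+Q^2/\rho)$. That form can fail when $\rho<|Q|$ [WY].

Theorem A is a special case of the next result. Fix coupling vectors $a_1,\dots,a_k\in\mathbb R^d$ with
$$a_i\cdot a_j=-1\quad(i\ne j).$$
For $k=1$ this is no restriction. Put
$$w_i=\frac1{1+|a_i|^2},\qquad w_0=1-\sum_{i=1}^kw_i.$$
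The vectors $\sqrt{w_i}\,(1,a_i)$ are orthonormal, so $w_0\ge0$ by Bessel's inequality.

**Theorem B.** *Let $n\ge3$ and let $\Sigma$ be a horizon. Let $\varphi:M\to\mathbb R^d$ be smooth with $\varphi=O_1(|x|^{-\tau})$, and let $E_1,\dots,E_k$ be electric fields with charges $Q_i$. Assume*
$$R\ge\frac{n-1}{n-2}|\nabla\varphi|^2+(n-1)\sum_{i=1}^k\Big((n-2)e^{2a_i\cdot\varphi}|E_i|^2+2\sqrt{w_i}\,e^{a_i\cdot\varphi}|\operatorname{div}E_i|\Big). \tag{1.2}$$
*Then $m>\sum_i\sqrt{w_i}\,|Q_i|$. Hence there is a unique $\mu>0$ with*
$$m=\sum_{i=0}^kw_im_i,\qquad\text{where } m_0=\mu,\quad m_i=\sqrt{\mu^2+Q_i^2/w_i}\quad(i\ge1).$$
*For this $\mu$,*
$$\rho\le\prod_{i=0}^k(\mu+m_i)^{w_i}. \tag{1.3}$$
*Equality holds if and only if the data are isometric to*
$$g=\Big(\prod_{i=1}^kH_i^{w_i}\Big)^{\frac2{n-2}}g_\mu,\qquad\varphi=-\sum_{i=1}^kw_ia_i\log H_i,\qquad H_i=1+\frac{m_i-\mu}{r^{n-2}}, \tag{1.4}$$
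*with $E_i$ the radial divergence-free field of charge $Q_i$.*

Theorem A is the case $k=1$, $a_1=0$, $\varphi=0$. For $k=1$ and general $a_1$, the models (1.4) are the dilaton black holes of [GM, GHS]. When the $a_i$ form a regular simplex centered at $0$ and $(n,k)=(3,4)$ or $(4,3)$, they are the static black holes of STU supergravity; compare [CGP].

**Corollary C.** *Let $n=3$ and let $\Sigma$ be a horizon, so that $|\Sigma|=4\pi\rho^2$. Suppose that $\varphi=O_1(|x|^{-\tau})$, that $e^{-2\varphi}E$ and $B$ are divergence-free electric fields with charges $Q_E$ and $Q_B$, and that*
$$R\ge2|\nabla\varphi|^2+2e^{-2\varphi}(|E|^2+|B|^2).$$
*Then*
$$m\ge\tfrac12\sqrt{\rho^2+2(Q_E^2+Q_B^2)}.$$
*Equality holds exactly for the canonical slice of Gibbons's dilaton black hole and for its magnetic dual.*

This is [KWY2, Conjecture 1.7] for source-free fields. As printed, that conjecture also allows arbitrary compactly supported charge densities. Some bound on them, such as (1.2), is necessary; compare [Mc1]. Indeed, if $R\ge0$ everywhere and $R\ge\epsilon|x|^{-7/2}$ near infinity, then a Coulomb field of any charge, cut off inside a large enough sphere, satisfies $R\ge2|E|^2$.

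### The idea

Raulot [R2] studies the extremal case $m=|Q|$ on manifolds with cylindrical ends. There $E=\pm\frac1{n-2}\nabla\log V$, where $V$ is the squared norm of a charged parallel spinor. The metric $V^{2/(n-2)}g$ absorbs the electric field, has mass $m-|Q|$, and shrinks a cylindrical end to a point. An uncharged theorem then applies. McCormick [Mc2] uses a related conformal reduction, and notes that it gives no Penrose inequality because the conformal factor is not controlled on the boundary.

We use a non-extremal version of Raulot's mechanism. The stability of the horizon lets us *create* cylindrical ends that carry the electric flux and preserve the energy condition. We then stop the conformal factor at a prescribed positive level, so the cylinders shrink by at most a fixed factor. In the setting of Theorem A, for each $\theta\in(0,1)$, this lowers the mass by at least $\theta|Q|$ and multiplies $\rho$ by at least $1-\theta^2$, up to arbitrarily small errors. The uncharged Penrose inequality gives
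$$m-\theta|Q|\ge\tfrac12(1-\theta^2)\rho,$$
and it remains to choose $\theta$.

## 2. The uncharged inequality on glued manifolds

Our one deep input is the following.

**Theorem R** ([B] for $n=3$, [BL] for $n\le7$, [BZ] in general). *Let $(P,g)$ be smooth, connected and complete, with one end, which is asymptotically flat. Suppose $R\ge0$, and suppose $\partial P$ is nonempty and compact, with mean curvature $H\le0$ for the normal pointing into $P$. Then*
$$m\ge\tfrac12\big(A(P,g)/\omega\big)^{\frac{n-2}{n-1}}.$$
*If $\partial P$ is a horizon and equality holds, then $(P,g)$ is a Schwarzschild exterior.*

This form follows by applying the cited theorems outside the outermost minimizing enclosure of $\partial P$. That enclosure is minimal because $H\le0$. It may be singular when $n\ge8$, which [BZ, Theorem 1.2] allows. Thus for $n\ge8$ our results rely on the preprint [BZ]. We use the rigidity statement only when all charges vanish.

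Put
$$\kappa=\frac{n-2}{4(n-1)},\qquad L=-\Delta+\kappa R,\qquad\alpha=\frac{2(n-1)}{n-2}.$$

**Fluxes.** Let $Y$ be a vector field that is continuous and square integrable near infinity, with integrable divergence there. Set
$$F(Y)=\frac1{(n-2)\omega}\lim_{r\to\infty}\int_{S_r}\langle Y,\nu\rangle,$$
and write $F(u)=F(\nabla u)$ for functions. If $b$ is bounded and continuous, with $\nabla b\in L^2$ and $b-\ell\in L^{2n/(n-2)}$ near infinity for a constant $\ell$, then
$$F(bY)=\ell F(Y). \tag{2.1}$$
Indeed, $r^{-1}\int_{r<|x|<2r}|b-\ell||Y|\to0$ by Hölder's inequality. We use (2.1) whenever we integrate by parts at infinity.

**Glued manifolds.** A *glued manifold* $(P,g)$ is a connected complete manifold made from finitely many smooth pieces by identifying isometric compact boundary components, called *seams*. We require:

* All boundary components of all pieces are compact and minimal.
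* All ends are asymptotically flat. Either there is one end and $\partial P\neq\emptyset$, or there are two ends and $\partial P=\emptyset$.
* $R\ge0$ outside a compact set, and the form $\int|\nabla\zeta|^2+\kappa R\zeta^2$ is coercive on $\mathcal D=\{\zeta\in L^{2n/(n-2)}:\nabla\zeta\in L^2\}$.

Here $R$ is computed piecewise. The last condition holds whenever $R\ge0$, by the Sobolev inequality. The metric is Lipschitz in Fermi coordinates at the seams. The quantities $m$ and $F$ refer to the first end.

Equations are understood weakly, with the Neumann condition on $\partial P$. A function *has limits* $\ell_a$ if it differs by an element of $\mathcal D$ from a smooth function equal to $\ell_a$ far out in the $a$-th end. For $f\in L^1\cap L^\infty$, the Lax–Milgram theorem gives a unique solution of $Lu=f$ with prescribed limits. It lies in $W^{2,p}_{\rm loc}$ for all $p<\infty$ and tends to its limits at infinity. It is positive if $f\ge0$ and the limits are nonnegative and not all zero.

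On a one-ended glued manifold, write
$$A(u)=A(P,u^{4/(n-2)}g)=\inf_\Omega\int_{\partial\Omega}u^\alpha .$$

**Lemma 1.** *Let $P$ be a glued manifold.*

*(a) Suppose $P$ has one end, $Lu=f\ge0$ with $f\in L^1\cap L^\infty$, and $u$ has limit $\ell>0$. Then*
$$\ell^2m-2\ell F(u)\ge\tfrac12\big(A(u)/\omega\big)^{\frac{n-2}{n-1}}.$$

*(b) Suppose $P$ has two ends, $Lu=0$, and $u$ has limits $(1,0)$. Then $m\ge2F(u)$. If equality holds, then $u^{4/(n-2)}g$ is Ricci-flat away from the seams.*

*Proof.* (a) The mean curvatures agree across each seam. Miao's smoothing [Mi, §3] therefore gives smooth metrics $g_\delta\to g$ uniformly, equal to $g$ outside the $\delta$-neighborhood of the seams, with uniformly bounded scalar curvatures $R_\delta$.

Let $0\le\chi_\delta\le1$ be compactly supported cutoffs equal to $1$ on sets exhausting $P$. Then $\chi_\delta R_\delta\to R$ in $L^1\cap L^n$. Choose smooth compactly supported $f_\delta\ge0$ with $f_\delta\to f$ in $L^1\cap L^n$. For small $\delta$ the Neumann problems
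$$(-\Delta_{g_\delta}+\kappa\chi_\delta R_\delta)u_\delta=f_\delta,\qquad u_\delta-\ell\in\mathcal D,$$
are uniformly coercive, and $u_\delta-u\to0$ in $\mathcal D$. The De Giorgi–Nash–Moser estimates on unit balls give uniform Hölder bounds, so $u_\delta\to u$ uniformly. Integrating the equation against a fixed cutoff of the end gives $F(u_\delta)\to F(u)$.

The metric $u_\delta^{4/(n-2)}g_\delta$ is smooth and has minimal boundary. Its scalar curvature has the sign of $f_\delta+\kappa(1-\chi_\delta)R_\delta u_\delta\ge0$. Since $u_\delta$ is harmonic near infinity, this metric is asymptotically flat, with mass $\ell^2m-2\ell F(u_\delta)$. Apply Theorem R and let $\delta\to0$. The quantity $A$ is continuous under uniform convergence of metrics.

(b) Apply the same approximation to the solution with limits $(1,\ell')$, where $\ell'>0$. Cut off the second end of the resulting smooth manifold along a large coordinate sphere. This boundary has $H<0$, so Theorem R shows that the mass is nonnegative. Letting $\delta\to0$ and then $\ell'\to0$ gives $m\ge2F(u)$.

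Suppose equality holds. Let $g_s=g+s\dot g$, where $\dot g$ is compactly supported away from the seams. For small $|s|$ this is a glued manifold of mass $m$. Its solution $u_s$ satisfies
$$(n-2)\omega F(u_s)=\min_\zeta\int_P\big(|\nabla\zeta|^2_{g_s}+\kappa R_{g_s}\zeta^2\big)\,dV_{g_s},$$
where $\zeta$ ranges over functions with limits $(1,0)$. By the inequality just proved, this is maximal at $s=0$.

By uniform coercivity the minimum is differentiable in $s$, and its derivative at $0$ can be computed with $\zeta=u$ held fixed. With $\zeta=u$, the integral differs by a constant from $\kappa$ times the total scalar curvature of $u^{4/(n-2)}g_s$. So the Einstein tensor of $u^{4/(n-2)}g$ vanishes away from the seams. ∎

## 3. Attaching cylinders to the horizon

Let $\Sigma=\bigsqcup_j\Sigma_j$ be a horizon, with induced metric $\gamma$, second fundamental form $\mathrm{II}$, and unit normal $\nu$ pointing into $M$. On each $\Sigma_j$ let $\psi>0$ be a first eigenfunction of the stability operator:
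$$-\Delta_\gamma\psi+\tfrac12\big(R_\gamma-R-|\mathrm{II}|^2\big)\psi=\lambda_j\psi.$$
The variation $\psi\nu$ does not decrease area, so $\lambda_j\ge0$.

For $0<T\le\infty$, form $P_T$ by gluing to $M$, along $z=0$, the *necks*
$$C_j=\Sigma_j\times\{-T\le z\le0\},\qquad g=\psi^2dz^2+\gamma.$$
This warping is classical [GL] and is used for horizons in [MS]. The slices $z=\text{const}$ are totally geodesic. The scalar curvature of the neck is
$$R_\gamma-2\psi^{-1}\Delta_\gamma\psi=R|_\Sigma+|\mathrm{II}|^2+2\lambda_j\ge R|_\Sigma. \tag{3.1}$$
If $R\ge0$ on $M$ and $T<\infty$, then $P_T$ is a glued manifold.

**Lemma 2.** *Let $T<\infty$.*

*(a) $A(P_T,g)=|\Sigma|$.*

*(b) Let $O_j$ be disjoint open neighborhoods of the $C_j$. If exterior regions $\Omega_l\subset P_T$ satisfy $|\partial\Omega_l|\to|\Sigma|$, then $|\partial\Omega_l\cap O_j|\to|\Sigma_j|$ for each $j$, and $|\partial\Omega_l\setminus\bigcup_jO_j|\to0$.*

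*Proof.* (a) For an exterior region $\Omega$, put $\Omega'=\Omega\cap M$. The two boundaries agree in the interior of $M$. The unit field $\psi^{-1}\partial_z$ is divergence-free on $C_j$, so the divergence theorem on $\Omega\cap C_j$ gives
$$|\partial\Omega'\cap\Sigma_j|\le|\partial\Omega\cap C_j|. \tag{3.2}$$
Hence $|\partial\Omega|\ge|\partial\Omega'|\ge|\Sigma|$. Equality holds for $\Omega=P_T$.

(b) By the isoperimetric inequality, the sets $M\setminus\Omega_l'$ have bounded volume. So every subsequence has a further subsequence along which $\Omega_l'\to\Omega'$ in $L^1_{\rm loc}$. Here $K=M\setminus\Omega'$ has finite volume and $|\partial\Omega'|\le|\Sigma|$.

Far out, the unit normal field $\mathbf n$ of the coordinate spheres has positive divergence. For almost every large $r$, the divergence theorem gives
$$|\Sigma|\le\big|\partial(\Omega'\cup\{|x|>r\})\big|\le|\partial\Omega'|-\int_{K\cap\{|x|>r\}}\operatorname{div}\mathbf n .$$
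Thus $K$ is essentially bounded, and $\Omega'=M$ because $\Sigma$ is strictly outer-minimizing.

Lower semicontinuity of perimeter and (3.2) now give $\liminf_l|\partial\Omega_l\cap O_j|\ge|\Sigma_j|$ for each $j$. Since the total area tends to $\sum_j|\Sigma_j|$, both claims follow. ∎

## 4. Removing the charge

All our results follow from one statement about a single vector field.

**Theorem D.** *Let $\Sigma$ be a horizon, and let $c:[0,1]\to(1,\infty)$ be smooth and nonincreasing. Let $X$ be an electric field such that, at every point of $M$,*
$$S(t):=\kappa R-t\operatorname{div}X-c(t)|X|^2\ge0\qquad\text{for all }t\in[0,1]. \tag{4.1}$$
*Define*
$$h(t)=\frac1{c(t)-t^2},\qquad U(t)=\exp\Big(-\int_t^1s\,h(s)\,ds\Big),\qquad U_0=U(0).$$
*Then*
$$m\ge2F(X)+\tfrac12U_0^2\rho. \tag{4.2}$$
*If equality holds, then $M$ can be identified with a Schwarzschild exterior (1.1) in such a way that*
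$$g=U(N)^{-\frac4{n-2}}g_\mu,\qquad X=h(N)\nabla N,\qquad S(N)=0. \tag{4.3}$$

Gradients are taken with respect to $g$. We prove (4.2) here and the equality statement in §5.

Taking $t=0$ in (4.1) gives $\kappa R\ge c(0)|X|^2\ge|X|^2$. Extend $X$ to the necks by
$$X=\xi\,\psi^{-1}\partial_z,\qquad\xi=\langle X,\nu\rangle|_\Sigma.$$
This field is divergence-free on the necks. Its normal component is continuous across $\Sigma$, so $\operatorname{div}X$ has no singular part there. On the necks, (3.1) gives
$$\kappa R\ge c(0)\xi^2\ge c(t)|X|^2.$$
So (4.1) holds on every piece of $P_T$.

Fix a finite $T>1/U_0$. Below, $C$ denotes constants independent of $T$.

**Step 1: the conformal factor.** Let $b$ be the continuous function equal to $0$ on $(-\infty,U_0-1/T]$, affine on $[U_0-1/T,U_0]$, and equal to $\min(x,1)$ for $x\ge U_0$. Put $\mathcal B(x)=\int_{-\infty}^xb$. The functional
$$\int_{P_T}\tfrac12|\nabla u|^2+\kappa R\,\mathcal B(u)$$
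is continuous, strictly convex and coercive on $1+\mathcal D$. Let $u=u_T$ be its minimizer. Truncation to $[U_0-1/T,1]$ does not increase the functional. Therefore
$$U_0-1/T\le u\le1,\qquad\Delta u=\kappa R\,b(u), \tag{4.4}$$
with the Neumann condition on $\partial P_T$.

In particular, $Lu=\kappa R(u-b(u))\ge0$. Lemmas 1(a) and 2(a) give
$$m-2F(u_T)\ge\tfrac12(U_0-1/T)^2\rho. \tag{4.5}$$

Fix a smooth function $0\le\zeta\le1$ on $M$ that vanishes near $\Sigma$ and equals $1$ near infinity. Extend it by zero to the necks. Comparing the energies of $u$ and $\zeta$ gives $\int|\nabla u|^2\le C$. Testing (4.4) with $1-\zeta$ then gives $\int(1-\zeta)\kappa R\,b(u)\le C$. Since $\kappa R\ge|X|^2$, we obtain
$$\int_{P_T}|\nabla u|^2+\int_{\{u>U_0\}}|X|^2\le C. \tag{4.6}$$

**Step 2: a divergence identity.** The function $U$ is an increasing homeomorphism from $[0,1]$ onto $[U_0,1]$. Put
$$N=N_T=U^{-1}(\max(u,U_0)).$$
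On $\{N>0\}$ we have $\Delta u=\kappa Ru$ and $\nabla u=Nhu\nabla N$, where $h$ and $c$ are evaluated at $N$. On this set define
$$W=h\nabla N-X,\qquad Y=Nu\nabla u-N^2u^2X=N^2u^2W.$$
Differentiating gives
$$\operatorname{div}Y=Nu^2\Big[\kappa R-N\operatorname{div}X+(1+N^2h)\big(h|\nabla N|^2-2\langle\nabla N,X\rangle\big)\Big].$$
Since $1+N^2h=ch$, this becomes
$$\operatorname{div}Y=Nu^2\big(S(N)+c|W|^2\big)\ge0. \tag{4.7}$$
The identity also holds weakly across $\Sigma$, because neither $\Delta u$ nor $\operatorname{div}X$ has a singular part there.

**Step 3: integration.** Let $\eta=1$ on $M$ and $\eta=1+z/T$ on the necks, so that $\eta=0$ on $\partial P_T$. For small $\delta>0$, let $\chi$ be a smooth function with $\chi=0$ on $[0,\delta]$, $\chi=1$ on $[2\delta,1]$, and $0\le\chi'\le2/\delta$.

Extend $Y$ by zero to $\{N=0\}$. By (2.1),
$$\int_{P_T}\operatorname{div}\big(\eta\,\chi(N)Y\big)=(n-2)\omega\big(F(u)-F(X)\big).$$
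The term in which the derivative falls on $\chi$ is controlled by
$$\chi'(N)\langle\nabla N,Y\rangle=\chi'(N)N^2u^2\big(h|\nabla N|^2-\langle\nabla N,X\rangle\big)\ge-\chi'(N)N^2\frac{|X|^2}{4h}\ge-2\delta\,c(0)|X|^2.$$
The integral of the right side tends to zero as $\delta\to0$ with $T$ fixed.

For the term in which the derivative falls on $\eta$, note that $|Y|\le|\nabla u|+|X|\mathbf 1_{\{u>U_0\}}$ and $\int|\nabla\eta|^2\le C/T$. By (4.6), its integral is at most $CT^{-1/2}$ in absolute value.

Letting $\delta\to0$, we obtain
$$0\le I_T:=\int_{\{N>0\}}\eta Nu^2\big(S(N)+c|W|^2\big)\le(n-2)\omega\big(F(u_T)-F(X)\big)+CT^{-1/2}.$$
Together with (4.5), this gives
$$m-2F(X)-\tfrac12U_0^2\rho\ge\frac{2I_T}{(n-2)\omega}-CT^{-1/2}. \tag{4.8}$$
Letting $T\to\infty$ proves (4.2).

## 5. The equality case of Theorem D

Assume equality in (4.2). Then $I_T\to0$ by (4.8).

**Step 1: passage to the limit.** By (4.4) and local $W^{2,p}$ estimates, a subsequence of $u_T$ converges in $C^1_{\rm loc}(P_\infty)$ to a function $u\in W^{2,p}_{\rm loc}$ with
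$$U_0\le u\le1,\qquad0\le\Delta u\le\kappa Ru.$$
By (4.6) and the Sobolev inequality on $M$, $u$ has limit $1$ in the asymptotically flat end. The functions $N_T$ converge locally uniformly to $N=U^{-1}(u)$.

Almost everywhere,
$$\nabla\max(u_T,U_0)-N_Tu_TX=N_Tu_TW\,\mathbf 1_{\{N_T>0\}}.$$
The right side tends to zero in $L^2_{\rm loc}$, because $I_T\to0$ and $N_T^2\le N_T$. Similarly $N_TS(N_T)\to0$ in $L^1_{\rm loc}$. Hence on each piece of $P_\infty$,
$$\nabla u=NuX,\qquad N\,S(N)=0. \tag{5.1}$$
In particular $F(u)=F(X)$, and so
$$m-2F(u)=\tfrac12U_0^2\rho. \tag{5.2}$$

**Step 2: behavior on the necks.** On the $j$-th neck, $X$ is parallel to $\partial_z$, so $u$ depends only on $z$. Since $\Delta u=\psi^{-2}u''\ge0$ and $u$ is bounded on $(-\infty,0]$, it is nondecreasing in $z$.

Evaluate (5.1) along a fixed $z$-line. This gives $h(N)N'=k_j$ wherever $N>0$, for a constant $k_j$. So one of the following holds:

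1. There is a finite $z_j\le0$ such that $u=U_0$ for $z\le z_j$ and $u>U_0$ for $z_j<z\le0$.
2. On this neck, $u$ is a constant greater than $U_0$.

In both cases $u$ is constant far down the neck. Fix a finite $T$ so large that $u$ is locally constant near the boundary of $P=P_T$. Lemma 1(a) applies to $u$ on $P$, and together with (5.2) it gives
$$A(u)\le U_0^\alpha|\Sigma|. \tag{5.3}$$

Since $u\ge U_0$, a minimizing sequence for $A(u)$ satisfies the hypothesis of Lemma 2(b). If case 2 occurred on $C_j$, we would have $u\ge U_1>U_0$ near $C_j$ for some constant $U_1$. Lemma 2(b) would then give
$$A(u)\ge U_0^\alpha|\Sigma|+(U_1^\alpha-U_0^\alpha)|\Sigma_j|,$$
contradicting (5.3). So case 1 holds on every neck.

Put
$$M'=M\cup\bigcup_j\big(\Sigma_j\times[z_j,0]\big).$$
Its boundary is minimal. On $\partial M'$ we have $N=0$ and $\nabla u=0$.

**Step 3: a variation.** We use the doubling of Bunting–Masood-ul-Alam [BM] and the variation that generates Bray's flow [B].

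The double of $M'$ is a glued manifold with two ends. Let $u_+$ and $u_-$ solve $Lu_\pm=0$ on it, with limits $(1,0)$ and $(0,1)$. They are positive and are exchanged by the reflection. On $M'$, the function $v=u_+-u_-$ vanishes on $\partial M'$ and has limit $1$, so $0\le v\le1$. We claim that
$$m\le F(u)+F(v). \tag{5.4}$$

Fix $0<\delta<1/2$. Choose a smooth convex function $\beta$ with $\beta(x)=0$ for $x\le\delta/2$ and $\beta(x)=x-\delta$ for $x\ge2\delta$. Extend $\beta(v)$ by zero to $P$. Then
$$L\beta(v)=-\beta''(v)|\nabla v|^2-\kappa R\big(v\beta'(v)-\beta(v)\big)\le0,$$
and this function is bounded and integrable. So Lemma 1(a) applies to $u^\epsilon=u-\epsilon\beta(v)$ for small $\epsilon>0$. Its limit is $\ell=1-\epsilon(1-\delta)$.

The support of $\beta(v)$ meets the necks in a compact set on which $u>U_0$. Hence there is a fixed neighborhood $O$ of the necks on which $u^\epsilon\ge U_0$ for all small $\epsilon$. Everywhere else, $u^\epsilon\ge U_0-\epsilon$.

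Choose exterior regions $\Omega_\epsilon$ with $\int_{\partial\Omega_\epsilon}(u^\epsilon)^\alpha\le A(u^\epsilon)+\epsilon^2$. Since $U_0-\epsilon\le u^\epsilon\le u$, (5.3) implies $|\partial\Omega_\epsilon|\to|\Sigma|$. Lemma 2 now gives
$$A(u^\epsilon)+\epsilon^2\ge U_0^\alpha|\Sigma|-\alpha\epsilon\,|\partial\Omega_\epsilon\setminus O|=U_0^\alpha|\Sigma|-o(\epsilon).$$
By Lemma 1(a),
$$\ell^2m-2\ell\big(F(u)-\epsilon F(v)\big)\ge\tfrac12U_0^2\rho-o(\epsilon).$$
Subtract (5.2), divide by $\epsilon$, and let $\epsilon\to0$. The result is $(1-\delta)(m-F(u))\le F(v)$. Letting $\delta\to0$ proves (5.4).

Both $u$ and $u_++u_-$ satisfy the Neumann condition on $\partial M'$ and have limit $1$. Green's identity gives
$$(n-2)\omega\big(F(u_++u_-)-F(u)\big)=\int_{M'}(u_++u_-)Lu\ge0.$$
Combining this with (5.4) and Lemma 1(b),
$$m\le F(u)+F(v)\le F(u_++u_-)+F(u_+-u_-)=2F(u_+)\le m.$$
So equality holds throughout. It follows that $Lu=0$ and $u=u_++u_-$ on $M'$. By Lemma 1(b) and reflection, both metrics $g_\pm=u_\pm^{4/(n-2)}g$ are Ricci-flat in the interior of $M$.

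**Step 4: $N=v/u$.** Let $G(t)=\int_0^th$. By (5.1), $\nabla G(N)=X$ on $\{N>0\}$. Considering $(G(N)-\delta)_+$ as $\delta\to0$ shows that $G(N)$ is locally Lipschitz, with gradient $X\mathbf 1_{\{N>0\}}$.

Almost everywhere on the level set $\{u=U_0\}\cap M'$ we have $\Delta u=0$. Since $Lu=0$, it follows that $R=0$, and hence $X=0$, almost everywhere on that set. Therefore
$$h(N)\nabla N=X\quad\text{on }M',$$
and $N$ is smooth on each piece, up to its boundary.

Using $(U^2/h)'=U^2c'$, we find
$$\operatorname{div}(u^2\nabla N)=\frac{u^2}{h(N)}\big(\operatorname{div}X+c'(N)|X|^2\big)=-\frac{u^2}{h(N)}S'(N).$$
At a point where $0<N<1$, the nonnegative function $t\mapsto S(t)$ vanishes at the interior point $t=N$, so $S'(N)=0$. On the level sets $\{N=0\}$ and $\{N=1\}$, the left side vanishes almost everywhere. The normal component of $u^2\nabla N$ is continuous across the seams.

Thus $\operatorname{div}(u^2\nabla N)=0$, which means $L(Nu)=0$, weakly in the interior of $M'$. The function $Nu$ vanishes on $\partial M'$ and tends to $1$. By the maximum principle $Nu=v$. Hence
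$$u_\pm=\tfrac12u(1\pm N),$$
and in particular $N<1$.

**Step 5: identification.** Put
$$\Theta=\Big(\frac{1+N}{1-N}\Big)^{\frac2{n-2}},$$
so that $g_-=\Theta^{-2}g_+$. The function $\Theta$ is smooth and proper on $M$, and locally constant on $\Sigma$.

Both metrics are Ricci-flat. With derivatives taken in $g_+$, the conformal change formula for the Ricci tensor gives
$$(n-2)\Theta\nabla^2\Theta+\big(\Theta\Delta\Theta-(n-1)|\nabla\Theta|^2\big)g_+=0.$$
Hence $\nabla^2\Theta=2\lambda g_+$ and $|\nabla\Theta|^2=4\lambda\Theta$ for some function $\lambda$. Differentiating the second equation and using the first shows that $\lambda$ is constant. It is positive because $\Theta$ is not constant.

The function $s=\sqrt{\Theta/\lambda}$ satisfies $|\nabla s|=1$ and $\nabla^2s^2=2g_+$. It is proper and locally constant on $\Sigma$, and $M$ is connected. Its gradient flow therefore identifies $(M,g_+)$ with a truncated cone
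$$\big([s_0,\infty)\times\Sigma,\ ds^2+s^2\gamma_1\big).$$
Ricci-flatness gives $\operatorname{Ric}_{\gamma_1}=(n-2)\gamma_1$. Since $u_+\to1$, the metric $g_+$ has asymptotic volume ratio $1$, so $\gamma_1$ has volume $\omega$. By the rigidity in Bishop's theorem, $(\Sigma,\gamma_1)$ is the unit sphere.

Thus $g_+$ is Euclidean, and $\frac{1-N}{1+N}=\frac\mu2s^{2-n}$ for some $\mu>0$. It follows that
$$u^{\frac4{n-2}}g=\Big(\frac2{1+N}\Big)^{\frac4{n-2}}g_+=\Big(1+\frac\mu{2s^{n-2}}\Big)^{\frac4{n-2}}g_+.$$
This is the metric $g_\mu$, and $N$ is the function in (1.1).

It remains to locate $\Sigma$. The sphere $\{N=t\}$ has $g$-area
$$\omega\Big(\frac{2\mu}{(1-t^2)U(t)^2}\Big)^{\frac{n-1}{n-2}}.$$
Because $c>1$,
$$\frac d{dt}\log\frac1{(1-t^2)U(t)^2}=2t\Big(\frac1{1-t^2}-\frac1{c(t)-t^2}\Big)>0\qquad(0<t<1). \tag{5.5}$$
Since $\Sigma$ is minimal, it must be $\{N=0\}$. Together with (5.1) and Step 4, this proves (4.3) and completes the proof of Theorem D. ∎

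## 6. Proofs of Theorems A and B and Corollary C

**An algebraic identity.** Put
$$Z_i=\tfrac{n-2}2e^{a_i\cdot\varphi}E_i,\qquad d_i=\tfrac{n-2}2e^{a_i\cdot\varphi}\operatorname{div}E_i.$$
Each $Z_i$ is an electric field with $2F(Z_i)=Q_i$. Condition (1.2) says that
$$\mathcal E:=\kappa R-\tfrac14|\nabla\varphi|^2-\sum_i|Z_i|^2-\sum_i\sqrt{w_i}\,|d_i|\ge0.$$

Given $\theta_1,\dots,\theta_k\in[-1,1]$, set
$$s_i=\sqrt{w_i}\,\theta_i,\qquad X=\sum_is_iZ_i,\qquad\Xi=\sum_is_i\,a_i\otimes Z_i.$$
Then $\operatorname{div}X=\langle\nabla\varphi,\Xi\rangle+\sum_is_id_i$. Since $1+a_i\cdot a_j=\delta_{ij}/w_i$, we also have $|X|^2+|\Xi|^2=\sum_i\theta_i^2|Z_i|^2$. Consequently
$$\kappa R-t\operatorname{div}X-t^2|X|^2=\mathcal E+\sum_i\sqrt{w_i}\big(|d_i|-t\theta_id_i\big)+\big|\tfrac12\nabla\varphi-t\,\Xi\big|^2+\sum_i(1-t^2\theta_i^2)|Z_i|^2. \tag{6.1}$$
For $|t|\le1$, every term on the right is nonnegative. Up to a constant factor, the left side is the curvature term in Raulot's Schrödinger–Lichnerowicz formula [R2] for the field $\frac{2t}{n-2}X$.

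**The strict mass–charge inequality.** Take $\theta_i=\operatorname{sign}Q_i$. With $t=\pm1$, (6.1) gives $\kappa R\ge|\operatorname{div}X|+|X|^2$.

Double $M$, and extend $X$ to the second copy as minus its reflection. The normal component is then continuous across $\Sigma$, and the last inequality holds on both copies. Let $u>0$ solve $Lu=0$ with limits $(1,0)$. Then
$$\operatorname{div}(u\nabla u-u^2X)\ge|\nabla u-uX|^2.$$
Integrating gives $F(u)\ge F(X)$. Equality would force $\nabla\log u=X=O(|x|^{-1-\tau})$, which is impossible because $u\to0$ in the second end. By Lemma 1(b),
$$m\ge2F(u)>2F(X)=\sum_i\sqrt{w_i}\,|Q_i|.$$
The sum $\sum_{i=0}^kw_im_i$ increases strictly from $\sum_i\sqrt{w_i}\,|Q_i|$ to $\infty$ as $\mu$ runs over $[0,\infty)$. So the number $\mu>0$ in Theorem B exists and is unique.

**The Penrose inequality.** If all $Q_i$ vanish, then (1.3) reads $\rho\le2m$ and follows from Theorem R. In the equality case $g$ is Schwarzschild, so $R=0$, and (1.2) forces $E_i=0$ and $\varphi=0$.

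Now assume that some $Q_i\ne0$. Choose
$$\theta_i=\frac{Q_i}{\sqrt{w_i}\,(\mu+m_i)}.$$
Then
$$1-\theta_i^2=\frac{2\mu}{\mu+m_i}>0,\qquad s_iQ_i=w_i(m_i-\mu).$$
Define
$$h_i(t)=\frac1{1-t^2\theta_i^2},\qquad h=\sum_is_i^2h_i>0,\qquad c=t^2+\frac1h.$$
By Cauchy–Schwarz and $\sum_{i\ge1}w_i\le1$,
$$h'=2t\sum_iw_i(\theta_i^2h_i)^2\ge2th^2.$$
So $c$ is nonincreasing, and $c\ge c(1)>1$. Moreover,
$$\sum_ih_i^{-1}|Z_i|^2=\frac{|X|^2}h+\sum_ih_i^{-1}\Big|Z_i-\frac{s_ih_i}hX\Big|^2.$$
Substituting this into (6.1) gives
$$S(t)=\mathcal E+\sum_i\sqrt{w_i}\big(|d_i|-t\theta_id_i\big)+\big|\tfrac12\nabla\varphi-t\,\Xi\big|^2+\sum_ih_i^{-1}\Big|Z_i-\frac{s_ih_i}hX\Big|^2\ge0. \tag{6.2}$$

Theorem D therefore applies, with
$$2F(X)=\sum_is_iQ_i=m-\mu,\qquad U(t)^2=\prod_{i=1}^k\Big(\frac{1-\theta_i^2}{1-t^2\theta_i^2}\Big)^{w_i},\qquad U_0^2=\frac{2\mu}{\prod_{i=0}^k(\mu+m_i)^{w_i}}.$$
Inequality (4.2) becomes $\mu\ge\frac12U_0^2\rho$, which is (1.3).

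**Rigidity.** Suppose equality holds in (1.3). Then (4.3) holds. The Schwarzschild metric in (4.3) has mass $\frac12U_0^2\rho=\mu$.

By (1.1),
$$\frac{1-\theta_i^2N^2}{1-\theta_i^2}=H_i.$$
Thus $U(N)^{-2}=\prod_iH_i^{w_i}$, and $g$ is the metric in (1.4).

Since $S(N)=0$, every term of (6.2) vanishes at $t=N$. With $X=h(N)\nabla N$, this gives
$$Z_i=s_ih_i(N)\nabla N,\qquad\nabla\varphi=2N\,\Xi=-\sum_iw_i\,a_i\otimes\nabla\log H_i. \tag{6.3}$$
Since $\varphi\to0$ at infinity, $\varphi$ is as in (1.4).

The relation $w_j\,a_i\cdot a_j=\delta_{ij}-w_j$ now gives $e^{-a_i\cdot\varphi}=H_iU(N)^2$. So the first equation in (6.3) is equivalent to
$$E_i=\frac{Q_i}{(n-2)\mu}U(N)^2\nabla N. \tag{6.4}$$
The $g$-flux form of $U(N)^2\nabla N$ equals the $g_\mu$-flux form of the $g_\mu$-gradient of $N$. That form is closed and has total flux $(n-2)\omega\mu$. So (6.4) is the radial divergence-free field of charge $Q_i$.

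**The models attain equality.** Conversely, consider the data (1.4). They satisfy (6.4), hence (6.3), and so $X=h(N)\nabla N$. By (5.5), the boundary is minimal and the interior is foliated by strictly mean-convex spheres. So the boundary is a horizon.

The function $u=U(N)$ satisfies $\nabla u=NuX$. It also satisfies $Lu=0$, because $g_\mu$ is scalar-flat. Therefore
$$\kappa R=\frac{\Delta u}u=N\operatorname{div}X+\Big(N^2+\frac1{h(N)}\Big)|X|^2,$$
which says that $S(N)=0$. By (6.2) and (6.3), $\mathcal E=0$, so (1.2) holds with equality. From (1.4), the mass is $\sum_{i=0}^kw_im_i$ and $\rho=\prod_{i=0}^k(\mu+m_i)^{w_i}$. This proves Theorem B. ∎

**Proof of Theorem A.** Take $k=1$, $a_1=0$ and $\varphi=0$. Then $w_1=1$, $m_1=m$ and $\mu=\sqrt{m^2-Q^2}$, so (1.3) is the asserted inequality. In the coordinate $\bar r$ defined by $\bar r^{n-2}=r^{n-2}+m-\mu$, the metric (1.4) is
$$\big(1-2m\bar r^{2-n}+Q^2\bar r^{4-2n}\big)^{-1}d\bar r^2+\bar r^2g_{S^{n-1}}.$$
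This is the Reissner–Nordström–Tangherlini slice. ∎

**Proof of Corollary C.** Apply Theorem B with
$$E_1=e^{-2\varphi}E,\quad a_1=1,\qquad E_2=B,\quad a_2=-1.$$
Then $w_1=w_2=\frac12$, $2m=m_1+m_2$ and $m_i^2=\mu^2+2Q_i^2$. By (1.3),
$$4m^2-2(Q_1^2+Q_2^2)=2m_1m_2+2\mu^2=(m_1+\mu)(m_2+\mu)+(m_1-\mu)(m_2-\mu)\ge\rho^2.$$
Equality holds exactly when the data are given by (1.4) and $Q_1Q_2=0$. For $Q_2=0$ this is Gibbons's solution as written in [KWY2], whose radial coordinate is $r+Q_1^2/m$. For $Q_1=0$ it is the magnetic dual. ∎
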